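\documentclass[12pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\def\cC{\mathcal{C}}
\def\cF{\mathcal{F}}
\def\cM{\mathcal{M}}
\def\cN{\mathcal{N}}
\def\cP{\mathcal{P}}
\def\cZ{\mathcal{Z}}
\def\pQ{\partial Q}
\def\eps{\varepsilon}
\def\ls{\lesssim}
\def\gs{\gtrsim}

\numberwithin{equation}{section}

\begin{document}

\title{Polynomial mixing for dispersing billiards\\ with arbitrary flat points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider planar billiards with finite horizon whose scatterers are
smooth and strictly convex. No condition is placed on the zeros of the
curvature: they may have infinite order and fill a Cantor set of
positive length. We prove that the correlations of the collision map
always decay polynomially, with an exponent that is the same for all
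such tables.
\end{abstract}

\centerline{AMS classification numbers: 37C83, 37A25, 37D25}

\centerline{Keywords: Decay of correlations, dispersing billiards, flat points}

\section{Introduction}

A particle that bounces among convex obstacles is a basic model of
deterministic chaos. When the obstacles have positive curvature, the
collision map is ergodic and mixing \cite{Si}, and its correlations
decay exponentially \cite{Y98,C99}.

Chernov and Zhang \cite{CZ2} found that two zeros of the curvature
(\emph{flat points}) are enough to slow this down. In their tables a
periodic orbit runs between two walls $y=\pm(1+|x|^\beta)$, and they
bound the correlations by $n^{-(\beta+2)/(\beta-2)}$ times a power of
$\ln n$. Nearly matching lower bounds were given in \cite{BMT}. Flat
points in channels and cusps were treated by Zhang \cite{Z}, related
billiard flows by Bonnafoux \cite{Bo}, and geodesic flows with a flat
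closed geodesic by Lima, Matheus and Melbourne \cite{LMM}.

These papers start from an explicit description of the geometry near a
known family of trapping orbits. The trap is analyzed and removed, and
a Young tower is built over the rest \cite{Y99,CZ1}. A general convex
curve offers no such description. Its flat points can form any closed
nowhere dense set. The orbits that meet only flat points cannot be
listed, and it is not even obvious that they have measure zero. Grazing
collisions need not expand, and the usual distortion bounds fail. To
our knowledge, no rate of mixing was known in this generality.

We show that flat points, however they are arranged, can slow the
mixing down only to a polynomial rate. The exponent we obtain is
universal but very small, and we make no claim that it is optimal.

The proof uses neither a tower nor a growth lemma. We first bound the
measure of the trajectories that avoid curvature for a long time. This
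rests on the fiberwise Fourier calculus of Guillemin and Kazhdan
\cite{GK}. Fourier analysis in the fibers was recently used by
Rodriguez Hertz, Rodriguez Hertz and Wu \cite{RRW} to prove that flat
geodesics on nonpositively curved surfaces have measure zero; see also
\cite{Le}. We then prove quantitative versions of the local ergodic
theorem of Sinai and Chernov \cite{SC} and of their Ansatz; for the
qualitative theory in the plane see also \cite{CS}. Finally we insert
an averaging operator into the dynamics, in the spirit of \cite{LSV},
and iterate a weak Poincar\'e inequality, as is done for Markov
semigroups in \cite{RW}.

\section{Statement of results}

Let $Q$ be the complement, in a flat two-dimensional torus, of finitely
many disjoint compact convex scatterers with $C^\infty$ boundaries. We
freely lift scatterers and trajectories to the plane. We assume
\emph{finite horizon}: every straight line meets the interior of a
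scatterer. The free path $\tau$ then satisfies
$0<\tau_{\min}\le\tau\le\tau_{\max}<\infty$. The curvature of $\pQ$ is
denoted by $K\ge0$. The scatterers are \emph{strictly convex} if $\pQ$
contains no straight segment.

The collision space $\cM=\pQ\times[-\pi/2,\pi/2]$ has coordinates $r$
(arc length) and $\varphi$ (angle of reflection). The collision map
$\cF\colon\cM\to\cM$ preserves the probability measure
$d\mu={\rm const}\cdot\cos\varphi\,dr\,d\varphi$. We write
$$
 \cC_n(f,g)=\int f\cdot(g\circ\cF^n)\,d\mu-\int f\,d\mu\int g\,d\mu,
$$
and we denote by $\|\cdot\|_{C^\alpha}$ the H\"older norm.

\begin{theorem}\label{TmMain}
There is an absolute constant $a>0$ with the following property. If the
scatterers are strictly convex, then for all $0<\alpha\le1$, all
$\alpha$-H\"older functions $f,g$ on $\cM$ and all $n\ge1$,
\begin{equation}\label{main}
 |\cC_n(f,g)|\le{\rm const}\cdot
 \|f\|_{C^\alpha}\|g\|_{C^\alpha}\,n^{-a\alpha},
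\end{equation}
where the constant factor depends only on $Q$. If $\pQ$ contains
straight segments, then {\rm(\ref{main})} holds provided that $\cF$ is
mixing.
\end{theorem}

\noindent{\em Remark}. In the strictly convex case ergodicity and mixing
are conclusions, not hypotheses. Strict convexity enters only in the
last paragraph of the proof. Only a fixed finite number of derivatives
of $\pQ$ is used. We do not treat corners or infinite horizon.

\section{Proof of the main Theorem}

We write $A\ls B$ if $A\le{\rm const}\cdot B$ with a constant depending
only on $Q$. In exponents, $C$ and $b$ stand for large and small
positive \emph{absolute} constants, which may change from line to line.
We ignore rounding to integers and null sets of singular trajectories.

A point $z\in\cM$ is identified with the free flight that starts at
$z$. We put $z_j=\cF^jz$ and denote by $K_j$, $c_j$, $\tau_j$ the values
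of $K$, $c=\cos\varphi$ and $\tau$ at $z_j$. The \emph{depth} of a line
in a scatterer that it meets is its distance to the nearer parallel
tangent line of that scatterer. Let $d(z)$ be the smaller of two
numbers: the depth of the flight $z$ in the scatterer on which it ends,
and the distance from $z$ to the scatterers on which it neither starts
nor ends. Thus $d$ measures how close the flight comes to a tangency,
and
\begin{equation}\label{dsmall}
 \mu\{d\le\delta\}\ls\delta .
\end{equation}

Our first proposition says that few trajectories avoid curvature, even
among the nearly tangent ones.

\begin{proposition}\label{PrTrap}
There is an absolute constant $a_0>0$ such that for all $t\ge1$ and
$\delta\le1/t$
\begin{align}
 \mu\{K_1,\dots,K_t\le1/t\}&\ls t^{-a_0},\label{trap1}\\
 \mu\{d\le\delta\ \text{ and }\ K_0,K_{-1},\dots,K_{-t}\le1/t\}
 &\ls\delta\,t^{-a_0}.\label{trap2}
\end{align}
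\end{proposition}

From it we will derive two properties of $\cF$. Given a small $\eta>0$,
put $T=\eta^{-20}$. An \emph{$\eta$-partition} is a finite partition
$\cP$ of $\cM$ into polygonal cells of diameter $\ls\eta^2$ whose
boundaries have total length $\ls\eta^{-4}$. The conditional
expectation with respect to $\cP$ is denoted by $P$. In the next two
statements $h,h'$ are arbitrary functions that are constant on the cells
and bounded by $1$.

\begin{proposition}\label{PrInv}
For every small $\eta$ and every $n\ge T$ there is an $\eta$-partition
such that, for all $T\le l,l'\le n$, the functions $F=h\circ\cF^{-l}$
and $G=h'\circ\cF^{l'}$ satisfy
$$
 \Bigl|\int FG\,d\mu-\int PF\cdot PG\,d\mu\Bigr|\ls\eta^{b}.
$$
\end{proposition}

\begin{proposition}\label{PrPoin}
There is an absolute constant $C_*$ such that the following holds under
the hypotheses of Theorem~\ref{TmMain}. If $N$ is large,
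$\eta\le N^{-C_*}$ and $\cP$ is an $\eta$-partition, then
$F=h\circ\cF^{-T}$ and $G=h'\circ\cF^{T}$ satisfy
$$
 \Bigl\|F-\int F\,d\mu\Bigr\|_1\ls N^{-b}+N^{C_*}\|F-G\|_1 .
$$
\end{proposition}

The first property says that averaging over the cells hardly affects
the correlation between the distant past and the distant future. The
second says that a function of the distant past can be close to a
function of the distant future only if it is nearly constant.

We now deduce Theorem~\ref{TmMain}. We may assume that $f$ and $g$ have
norm at most $1$ and that $\int g\,d\mu=0$. Put $k=N^{2C_*+2}$ and
$\eta=N^{-C}$, with $C\ge C_*$ so large that $k\eta^b\le1/N$ in
Proposition~\ref{PrInv}. Given a large $n$, choose $N$ so that
$2T(k+1)=n$. Then $N$ is comparable to a fixed positive power of $n$.
Take the partition of Proposition~\ref{PrInv} and define
$$
 g_0=Pg,\qquad g_{j+1}=P(g_j\circ\cF^{2T}).
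$$
These functions are bounded by $1$ and have mean zero. Replacing $f,g$
by $Pf,Pg$ changes $\cC_n$ by $O(\eta^{\alpha})$. For $j<k$,
Proposition~\ref{PrInv} with $F=Pf\circ\cF^{-(n-2T(j+1))}$ and
$G=g_j\circ\cF^{2T}$ gives
$$
 \bigl|\cC_{n-2Tj}(Pf,g_j)-\cC_{n-2T(j+1)}(Pf,g_{j+1})\bigr|\ls\eta^b .
$$
Summing over $j$, we get
$$
 |\cC_n(f,g)|\ls\eta^\alpha+1/N+\|g_k\|_2 .
$$
Since $P$ is an orthogonal projection,
$$
 \|g_j\|_2^2-\|g_{j+1}\|_2^2
 =\|g_j\circ\cF^{T}-g_{j+1}\circ\cF^{-T}\|_2^2 .
$$
For some $j<k$ this quantity is at most $1/k$. For that $j$,
Proposition~\ref{PrPoin} yields
$$
 \|g_k\|_2^2\le\|g_{j+1}\|_2^2\le\|g_{j+1}\|_1
 \ls N^{-b}+N^{C_*}k^{-1/2}\ls N^{-b}.
$$
This proves (\ref{main}). \qed

\section{Proof of Proposition~\ref{PrTrap}}\label{secTrap}

We recall some standard facts \cite{CM}. An oriented line has
coordinates $(y,\theta)$, where $\theta$ is its direction and $y$ its
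signed distance from an origin, which we place in the starting
scatterer. Distances between lines are measured in these coordinates,
and $d\mu={\rm const}\cdot dy\,d\theta$.

A one-parameter family of trajectories is called a \emph{front}. Its
transverse displacement $J$ is a linear function of time during each
flight, and $J'$ is the variation of $\theta$. After the usual change of
orientation at each collision, $J$ is continuous and $J'$ jumps by
$\kappa J$, where
$$
 \kappa=2K/c .
$$
The \emph{width} of a front is the integral of $|J|$ over its parameter.
A front is \emph{convex} if $JJ'\ge0$; this property persists in the
future. We also use two elementary facts: the cosine $c$ at a collision
is $\gs$ the depth, and $\sqrt K$ is Lipschitz, because $K\ge0$ is
$C^2$.

A \emph{fan} is either the family of rays leaving one point of $\pQ$, or
the family of lines that lie at a fixed small signed distance from the
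parallel tangent lines of a scatterer $O$. In the second case the rays
are followed from $O$ onwards, and $O$ is ignored on the first flight.
A fan is a convex front parametrized by $\theta$, and $J$ is comparable
to $1$ at the other scatterers met or passed on the first flight.

Fix a large $t$. Divide $\pQ$ into arcs of length comparable to
$h=t^{-0.01}$. Call an arc \emph{flat} if $K\le t^{-5}$ on it, and
\emph{curved} otherwise. Suppose that $K\le\beta$ on a subset of length
$e$ of an arc. Polynomial interpolation at $600$ points of this subset,
spaced $\gs e$ apart, shows that $K\ls\beta(h/e)^{599}+t^{-6}$ on the
whole arc. Hence, with $C_0=6000$, the set $V$ of the points of curved
arcs at which $K\le t^{-C_0}$ has length $\ls t^{-10}$.

Let $E_m$ be the set of $z$ whose next $m$ collisions all lie on flat
arcs or in $V$. We will prove that
\begin{equation}\label{Et}
 \mu(E_t)\ls t^{-0.01},
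\end{equation}
and that on every fan of the second kind, with offset at most $t^{-2}$,
\begin{equation}\label{Efan}
 \bigl|\{\theta\colon\text{the ray }\theta\text{ belongs to }E_{2t}\}\bigr|
 \ls t^{-0.005}.
\end{equation}
Replacing $t$ by $t^{1/C_0}$ in (\ref{Et}) gives (\ref{trap1}). The
time reversal of a flight with $d\le\delta$ lies on one of finitely many
families of fans, with offset at most $\delta$. So (\ref{trap2}) follows
by integrating (\ref{Efan}) over the offset.

Let $\Theta$ be the set of directions within $2t^{-0.1}$ of a tangent
direction of a flat arc. Then $|\Theta|\ls t^{-0.09}$. We use two
scales,
$$
 t^{-2}\le p\le t^{-0.98},\qquad w=p\,t^{0.04}.
$$
A flight is \emph{exceptional} if its direction is in $\Theta$ and its
line passes within $w$ of an endpoint of an arc or of a parallel tangent
line. Here only the scatterers within a fixed bounded distance are
considered. Then
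\begin{equation}\label{exc}
 \mu\{\text{exceptional flights}\}\ls w\,|\Theta|/h\ls w\,t^{-0.08}.
\end{equation}
The same bound holds for the $O(w)$-neighborhood of this set. A flight
$z$ is \emph{clear} if $d(z)>A_1p$ and every line within $A_1p$ of $z$
hits the scatterer on which $z$ ends in a flat arc. Here $A_1=A_1(Q)$ is
a large constant.

\begin{lemma}\label{LmPor}
Let $m\le2t$. On any fan, consider the rays of $E_m$ that have a first
non-clear flight $s<m$, and whose flights $0,\dots,s$ are not
exceptional. These rays have $\theta$-measure $\ls p/w$.
\end{lemma}

\proof Let $\theta$ be such a ray, and let $I$ be the interval of rays
within $\epsilon w/(s+1)$ of $\theta$, where $\epsilon=\epsilon(Q)$ is
small. Call a ray \emph{$l$-flat} if its first $l$ collisions lie on
flat arcs. We claim that for $l\le s+1$ the $l$-flat rays of $I$ form an
interval, possibly empty, on which the itinerary is constant and
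$\kappa\ls t^{-3}$ at each of these collisions. Such small values of
$\kappa$ change $J$ by at most a factor $2$ in $2t$ steps, so $J$ is
comparable to $l+1$ at the end of flight $l$.

Assume the claim for some $l\le s$. The flights number $l$ of the
$l$-flat rays then lie within $w/2$ of the corresponding flight of
$\theta$. If the direction of the latter is in $\Theta$, then none of
them passes through an endpoint or is tangent. So they all hit the same
arc, with $c\gs w$.

Otherwise their directions differ by at least $t^{-0.1}$ from all
tangent directions of flat arcs. Since $K$ is bounded, on each scatterer
the lines that hit flat arcs form intervals which are separated, from
each other and from the tangent lines, by intervals of width
$\gs t^{-0.2}\gg w$. Hence the rays that next hit a flat arc again form
an interval, and $c\gs t^{-0.1}$ for them. In both cases
$\kappa\ls t^{-5}/w\le t^{-3}$ on flat arcs, and the claim follows.

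Flight $s$ of $\theta$ is not clear. By the same two cases, some ray
within $O(p/(s+1))$ of $\theta$ is not $(s+1)$-flat. By the claim, one
of the two halves of $I$ consists of rays that are not $(s+1)$-flat,
apart from a set of length $O(p/(s+1))$. Such a ray belongs to $E_m$
only if its first collision with a curved arc lies in $V$. These rays
have measure $\ls t\,|V|\ls t^{-9}$.

Thus $\theta$ is an endpoint of an interval in which $E_m$ has density
$\ls p/w$. The Vitali covering lemma shows that the set of all such
$\theta\in E_m$ has measure $\ls p/w$. \qed\medskip

Clear trajectories are handled by an energy estimate. Let
$X=\cos\theta\,\partial_1+\sin\theta\,\partial_2$ be the generator of
the billiard flow on $Q\times S^1$.

\begin{lemma}\label{LmEn}
Let $u(x,\theta)$ be a real Lipschitz function on $Q\times S^1$ which
takes equal values before and after each reflection. Let $u_0(x)$ be its
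average over $\theta$. Then
$\|\nabla u_0\|_2^2\ls\|Xu\|_2\,\|\nabla_xu\|_2$.
\end{lemma}

\proof Write $u=\sum_ku_k(x)e^{ik\theta}$ and
$\partial=(\partial_1-i\partial_2)/2$. Then
$$
 (Xu)_k=\partial u_{k-1}+\bar\partial u_{k+1}.
$$
Let $\psi$ be the direction of the tangent to $\pQ$. The boundary
condition $u(x,\theta)=u(x,2\psi-\theta)$ says that $e^{ik\psi}u_k$ is
real on $\pQ$. When $\pQ$ is oriented with $Q$ on its left,
$d\psi=-K\,dr$. By Stokes' theorem, for $k\ge0$,
$$
 \|\partial u_k\|_2^2-\|\bar\partial u_k\|_2^2
 =\frac12\int_{\pQ}{\rm Im}\,(\bar u_k\,du_k)
 =\frac k2\int_{\pQ}K|u_k|^2\,dr\ge0 .
$$
Therefore, for $k\ge1$,
\begin{align*}
 \|\partial u_{k-1}\|_2^2-\|\partial u_{k+1}\|_2^2
 &\le\|\partial u_{k-1}\|_2^2-\|\bar\partial u_{k+1}\|_2^2\\
 &\le\|(Xu)_k\|_2\bigl(\|\partial u_{k-1}\|_2+\|\bar\partial u_{k+1}\|_2\bigr).
\end{align*}
Sum over odd $k$, note that $\|\partial u_k\|_2\to0$, and apply the
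Cauchy--Schwarz inequality. \qed

\begin{lemma}\label{LmClear}
The set of $z$ whose flights $0,\dots,t-1$ are all clear and not
exceptional has measure $\ls(pt)^{-1/2}$.
\end{lemma}

\proof Consider a flight from $O$ to $O'$. Let $\Omega$ be the open set
of lines that join $O$ to $O'$ without touching other scatterers, have
both ends in the interior of the union of the flat arcs, and have $c>p$
at both ends. Let $\rho$ be the distance from the line of the flight to
the complement of $\Omega$. For $(x,\theta)\in Q\times S^1$ define
$$
 u=\min\Bigl\{1,\ \min_j\Bigl(\frac{\rho_j}{p}
 +\frac{3s_j}{\tau_{\min}t}\Bigr)\Bigr\}.
$$
Here $j$ runs over the past, present and future flights of the
trajectory, and $s_j\ge0$ is the time separating the present moment from
flight $j$. Thus $s_j=0$ for the present flight.

Flights that lie beyond a flight with $\rho=0$ do not affect the
minimum. It follows that $u$ is continuous, also across tangencies, and
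that it is compatible with reflections. Moreover, all collisions between
the present and the minimizing flight lie on flat arcs and have $c>p$.
Hence that flight's line has derivative $O(1)$ with respect to $x$, and
$s_j$ has derivative $O(1/p)$. The derivatives with respect to $\theta$
are bounded as well. So $u$ is Lipschitz, and
$$
 |Xu|\ls1/t,\qquad|\nabla_xu|\ls1/p .
$$
The function $u_0$ vanishes on the curved arcs. These cover a fixed arc
of $\pQ$ on which $K>0$. By the Poincar\'e inequality and
Lemma~\ref{LmEn}, $\|u_0\|_2\ls(pt)^{-1/2}$.

If $z$ is as in the lemma and $A_1$ is large, then $\rho\ge p$ for its
flights $1,\dots,t-1$. So $u=1$ along flight number $t/2$. The lemma
follows from the invariance of $\mu$. \qed\medskip

To prove (\ref{Et}), take $p=t^{-0.98}$. By (\ref{exc}), the points with
an exceptional flight among the first $t$ have measure
$\ls tw\,t^{-0.08}=t^{-0.02}$. The remaining points of $E_t$ are covered
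by Lemma~\ref{LmPor}, applied to the fans issuing from the points of
$\pQ$, and by Lemma~\ref{LmClear}. These lemmas give $t^{-0.04}$ and
$t^{-0.01}$, respectively.

To prove (\ref{Efan}), take $p=t^{-1.005}$. Discard the rays with
$\theta\in\Theta$ and those covered by Lemma~\ref{LmPor}; they have
measure $\ls t^{-0.04}$. The remaining rays of $E_{2t}$ form two sets.
In $\Theta_1$, all $2t$ flights are clear and not exceptional. In
$\Theta_2$, there is a first exceptional flight $s\ge1$, and the earlier
flights are clear.

Thicken each ray by its parallel translates through distances at most
$p$. This produces sets $\tilde\Theta_i\subset\cM$ of measure comparable
to $p|\Theta_i|$. As long as a ray is clear and not exceptional, its
translates follow it at distance $O(p)$. During that time they cannot
return to $\tilde\Theta_i$. Indeed, a flight in $\tilde\Theta_i$ passes
within $2p$ of a scatterer or leaves one with depth at most $2p$.

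Consequently the sets $\cF^j\tilde\Theta_1$, $0\le j<t$, are disjoint
subsets of $E_t$. By (\ref{Et}), $tp|\Theta_1|\ls t^{-0.01}$, so that
$|\Theta_1|\ls t^{-0.005}$. Similarly, sending each translate to its
flight number $s$ maps $\tilde\Theta_2$ injectively into the
$O(w)$-neighborhood of the exceptional flights. By (\ref{exc}),
$p|\Theta_2|\ls w\,t^{-0.08}$, so that $|\Theta_2|\ls t^{-0.04}$.
Proposition~\ref{PrTrap} is proved. \qed

\section{Stable curves}

Fix a time horizon $n$; no constant below depends on it. A \emph{stable
curve} is a smooth level curve of $\theta_n$, the direction of flight
number $n$. Let $J_j>0$ be its transverse displacement at collision $j$,
normalized by $J_0=1$. Let $B_j$ be the value of $-J'/J$ just after that
collision. Then $B_n=0$ and
\begin{equation}\label{rec}
 B_j=\frac1{\tau_j+1/(\kappa_{j+1}+B_{j+1})},\qquad
 \frac{J_j}{J_{j+1}}=1+\tau_j(\kappa_{j+1}+B_{j+1}).
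\end{equation}
In particular $0\le B_j\ls1$, and $J$ is a convex nonincreasing function
of time. \emph{Unstable curves} are defined by time reversal.

Fix $\gamma=\min(a_0/100,10^{-3})$. For small $\sigma$, divide $\pQ$
into arcs of length comparable to $\sigma^\gamma$. On the double of each
arc, approximate $K$ within $\sigma^{10}$ by a Taylor polynomial of
fixed degree. Let $Z_\sigma\subset\pQ$ consist of the real parts of the
roots of these polynomials that fall in the corresponding doubled arcs.
This set has $\ls\sigma^{-\gamma}$ points. Put
$$
 \cZ(\sigma)=\{c\le\sigma^{0.6}\}\cup
 \{c\le\sigma^{4\gamma},\ {\rm dist}(r,Z_\sigma)\le\sigma^{1-\gamma}/c\}.
$$
Direct integration gives $\mu(\cZ(\sigma))\ls\sigma^{1+2\gamma}$.

Let $\ell$ be small and let $A\ge A_0$, where $A_0=A_0(Q)$ is large. We
say that $j$ has \emph{level} $i$ if $2^{-i-1}<J_j\le2^{-i}$, and we
then put $\sigma_j=2^{-i}\ell$. A point $z$ with $c_0\ge\ell^{0.1}$ is
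called \emph{$(\ell,A)$-regular} if:\smallskip

{\bf(R1)} $d(z_j)\ge A\ell J_j^{1/2}$ for $0\le j<n$;\smallskip

{\bf(R2)} $z_j\notin\cZ(\sigma_j)$ for $1\le j\le n$;\smallskip

{\bf(R3)} each level $i$ contains at most $(2^{-i}\ell)^{-1+12\gamma}$
indices $j$.

\begin{lemma}\label{LmDist}
If $z$ is $(\ell,A)$-regular, then the stable curve through $z$ extends
to width $\ell$ on both sides. Along this piece $W^s(z)$, the quantities
$\ln J_j$ and $B_0$ vary by $O(\ell^\gamma+1/A)$. Moreover,
$\cF^jW^s(z)$ has diameter $\ls j^{-0.4}$ for $1\le j\le n$.
\end{lemma}

\proof We extend the curve as long as each $J_j$ and $c_j$ stays within
a factor $2$ of its value at $z$. The estimates below improve these
factors, and (R1) prevents tangencies, so the extension reaches width
$\ell$. Let $\Delta$ denote variation along the curve. Consider a
collision $j\ge1$ and write $\sigma=\sigma_j$. We have
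$$
 |\Delta r|\ls\sigma/c\le\sigma^{0.4},\qquad
 |\Delta c|\ls\sigma(1+\kappa).
$$
If $\kappa\le\sigma^{-0.3}$, then $|\Delta c|/c\ls\sigma^{0.1}$. The
same applies to $j=0$. If $\kappa>\sigma^{-0.3}$, then
$K\gs\sigma^{0.3}$. Since $\sqrt K$ is Lipschitz, $K$ then remains
comparable to its value on an arc long enough for the tangent to turn
through an angle $\gg c$. Hence $d(z_{j-1})\ls c^2/K\ls c/\kappa$, and
(R1) gives $|\Delta c|/c\ls J_j^{1/2}/A$.

Next we estimate $\Delta K$. If $c\ge\sigma^{4\gamma}$, then
$$
 |\Delta K|\ls\sqrt K\,|\Delta r|+|\Delta r|^2
 \ls\sigma^\gamma K+\sigma^{2-\gamma}/c^2 .
$$
If $c<\sigma^{4\gamma}$, then by (R2) all roots of the Taylor polynomial
are at distance $\gs\sigma^{-\gamma}|\Delta r|$. So
$|\Delta K|\ls\sigma^\gamma K+\sigma^{10}$. Putting
$e_j=\sigma_j^\gamma+J_j^{1/2}/A$, we obtain in all cases
$$
 |\Delta\kappa_j|\ls e_j\kappa_j+\sigma_j^{2-16\gamma},\qquad
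 |\Delta\tau_j|\ls e_j .
$$

The first formula in (\ref{rec}) is monotone and $1$-Lipschitz in
$\kappa_{j+1}+B_{j+1}$. It is also homogeneous of degree one in
$(1/\tau_j,\kappa_{j+1},B_{j+1})$. So relative errors do not accumulate,
and absolute errors at most add up. As $e_j$ is nonincreasing, (R3)
gives
$$
 |\Delta B_j|\ls e_jB_j+\sum_{l>j}\sigma_l^{2-16\gamma}
 \ls e_jB_j+\sigma_j^{1-4\gamma}.
$$
By the second formula in (\ref{rec}),
$$
 |\Delta\ln(J_j/J_{j+1})|\ls
 e_j\min\{1,\ln(J_j/J_{j+1})\}+\sigma_j^{1-4\gamma}.
$$
By (R3) again, the sum of these terms over level $i$ is
$\ls(2^{-i}\ell)^\gamma+2^{-i/2}/A$. Summing over $i$ proves the
distortion bound. Finally, (R3) implies $j\ls1/\sigma_j$, and
$\cF^jW^s(z)$ has diameter $\ls\sigma_j^{0.4}$. \qed\medskip

Let $Y$ be the solution of the displacement equation with $Y=Y'=1$ just
after collision $0$. Let $Y_j$ be the value of $Y+Y'$ just after
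collision $j$. The numbers $Y_j$ increase, bound the derivative of the
dynamics in line coordinates, and satisfy $Y_j\gs j$ and
$Y_j\ge\kappa_j$ for $j\ge1$. Since the Wronskian of $Y$ and $J$ is
constant,
\begin{equation}\label{wron}
 Y_j\ls(j+1)/J_j .
\end{equation}
We say that $z$ has a \emph{$(\Lambda,\delta)$-approach} if
$d(z_j)\le\delta$ and $Y_j\le\Lambda$ for some $j\ge0$. Finally, put
$$
 U_N=\{K\ge1/(2N),\ c\ge1/(2N)\}.
$$

\begin{lemma}\label{LmMeas}
{\rm(a)} The points that are not $(\ell,\ell^{-1/2})$-regular have
measure $\ls\ell^b$. The points with $B_0\le\zeta$ have measure
$\ls\zeta^{a_0}$, provided that $n\ge\zeta^{-2}$.

{\rm(b)} Let $\Lambda\ge N$, $A\ell\le1/\Lambda$ and $\ell\le(2N)^{-10}$.
The points of $U_N$ that are not $(\ell,A)$-regular and have no
$(\Lambda,A\ell)$-approach have measure
$$
 \ls N\bigl(A\ell\Lambda^{-b}+\ell^{1+\gamma}\bigr).
$$
\end{lemma}

\proof Suppose that a level contains $t$ indices. By the convexity of
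$J$, we have $\kappa_l\ls1/t$ for all $l$ in the second half of these
indices. Hence, for $\gs t$ indices $j$ of that level, $z_j$ lies in a
fixed set $D_t$ of the form (\ref{trap1}), with $\mu(D_t)\ls t^{-a_0}$.

(a) Put $t_i=(2^{-i}\ell)^{-\gamma}$. Suppose that $i$ is the first
level with more than $t_i$ indices. Then the orbit visits $D_{t_i}$ at
least ${\rm const}\cdot t_i$ times in its first $O(t_i)$ steps. By
Markov's inequality this has probability $\ls t_i^{-a_0}$, and the sum
over $i$ is $\ls\ell^b$. If there is no such level, then (R3) holds, and
level $i$ ends after $O(t_i)$ steps. By (\ref{dsmall}), the conditions
(R1) and (R2) then fail with probability
$\ls\sum_it_i\,\ell^{1/2}2^{-i/2}\ls\ell^b$. The condition
$c_0\ge\ell^{0.1}$ fails with probability $\ls\ell^{0.2}$. Lastly,
$B_0\le\zeta$ implies that level $0$ has $\gs1/\zeta$ indices, and the
first argument applies.

(b) Each visit to $U_N$ divides $J$ by at least $1+\tau_{\min}/N$. So if
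$z\in U_N$ and $j$ has level $i$, then $z$ is one of the last
$O(N(i+1))$ visits to $U_N$ on the orbit leading to $z_j$. By the
invariance of $\mu$, for every measurable set $D$,
\begin{equation}\label{kac}
 \int_{U_N}\#\{j\text{ of level }i\colon z_j\in D\}\,d\mu(z)
 \ls N(i+1)\,\mu(D).
\end{equation}
With $D=\cZ(2^{-i}\ell)$, this shows that (R2) fails on a set of measure
$\ls N\ell^{1+\gamma}$. With $D=D_t$ and $t=(2^{-i}\ell)^{-1+12\gamma}$,
it shows that (R3) fails at level $i$ on a set of measure
$\ls N(i+1)t^{-1-a_0}$. The sum over $i$ is again
$\ls N\ell^{1+\gamma}$.

Now let (R1) fail at $j$. The cases with $J_j<\Lambda^{-1/4}$ have total
measure $\ls NA\ell\Lambda^{-1/9}$, by (\ref{dsmall}) and (\ref{kac}).
If $J_j\ge\Lambda^{-1/4}$ and $j\le\Lambda^{1/2}$, then $z$ has a
$(\Lambda,A\ell)$-approach by (\ref{wron}). If $J_j\ge\Lambda^{-1/4}$
and $j>\Lambda^{1/2}$, then convexity gives $\kappa_l\ls\Lambda^{-1/4}$
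for $j/2\le l\le j$. So $z_j$ lies in a set of the form (\ref{trap2}),
with $\delta=A\ell$ and $t$ comparable to $\Lambda^{1/4}$. By
(\ref{kac}), these cases have measure $\ls NA\ell\Lambda^{-b}$.
\qed\medskip

It remains to control approaches. The point is that a tangency either
occurs at a point of very small curvature, which is rare, or produces a
very large expansion on its colliding side.

\begin{lemma}\label{LmShave}
Let $\Lambda$ be large and $\rho\le\Lambda^{-C}$. There is a set
$\cN=\cN(\Lambda,\rho)$ with $\mu(\cN)\ls\rho^{1+\gamma}$ and the
following properties.

{\rm(a)} Let $z\notin\cN$ have a $(\Lambda,\delta)$-approach. Then every
$z'$ joined to $z$ by a path in $\cM$ of length at most $\rho$, in line
coordinates, has a $(2\Lambda,\delta+O(\Lambda\rho))$-approach.

{\rm(b)} On a convex front of length at most $\rho$, the points outside
$\cN$ that have a $(\Lambda,\delta)$-approach have total width
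$\ls\Lambda\delta$.
\end{lemma}

\proof Let $\cN$ consist of the $z$ such that, for some $j\ls\Lambda$,
one of two things happens. Either $c_j\le\rho^{0.6}$, or flight $j$ lies
within $\Lambda^2\rho$ of a parallel line that touches a nearby
scatterer at a point with $K\le\rho^{0.01}$. The directions of such
tangent lines have measure $\ls\rho^{0.01}$. Hence
$\mu(\cN)\ls\Lambda\rho^{1.2}+\Lambda^3\rho^{1.01}\ls\rho^{1+\gamma}$.

Let $z\notin\cN$ and $Y_j(z)\le\Lambda$. Take a path from $z$, of length
at most $\rho$, whose points all have the same itinerary up to collision
$i\le j$. At these collisions $K\ls\Lambda c$ and $c\ge\rho^{0.6}$ for
$z$. As long as the path has $Y\le2\Lambda$, we have
$|\Delta r|\ls\Lambda\rho/c$. Since $\sqrt K$ is Lipschitz, $\kappa$ and
$\tau$ then vary by $\ls\Lambda^C\rho^{0.1}$. By induction on the
collisions, $Y_i\le2\Lambda$ along the path, and its flights number $i$
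lie within $O(\Lambda\rho)$ of $z_i$.

For (a), let the approach of $z$ occur at flight $j$. Let $i<j$ be the
first flight at which the path meets a tangency, and let $i=j$ if there
is none. Then $Y_i(z')\le2\Lambda$ and
$d(z'_i)\le\delta+O(\Lambda\rho)$.

For (b), fix $j\ls\Lambda$. Let $z,z'\notin\cN$ be two points of the
front with $Y_j\le\Lambda$. We claim that the part of the front between
them meets no tangency before flight $j$. Otherwise let $i<j$ be the
first flight at which it does. Depth is monotone along a convex front,
so one of $z_i,z'_i$ ends on a scatterer with depth $D\ls\Lambda\rho$.
At the point of contact of the parallel tangent line,
$K>\rho^{0.01}$. So this collision has
$\kappa\gs(K/D)^{1/2}\ge\rho^{-0.4}>\Lambda$, which contradicts
$Y_j\le\Lambda$.

Thus all such points lie on one connected convex front at flight $j$.
On it, $\{d\le\delta\}$ is covered by boundedly many intervals of width
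$\ls\delta$. Widths do not decrease in time, and there are
$O(\Lambda)$ values of $j$. \qed

\begin{lemma}\label{LmDouble}
Let $\Lambda\ge N$ and $\delta\le\Lambda^{-C}$. The points of $U_N$ that
have a $(\Lambda,\delta)$-approach in both directions of time have
measure $\ls\delta^{1+\gamma/4}$.
\end{lemma}

\proof Let the past approach of $z$ occur on the flight $z_{-j}$, where
$1\le j\ls\Lambda$. This flight lies on a fan of the second kind with
offset at most $\delta$. An area preserving linear map and its inverse
have the same norm, and $\kappa_0\ls N$. Hence $z_{-j}$ has a
$(\Lambda^4,\delta)$-approach on a flight other than its first.

Cut each fan into pieces of length $\rho=\delta^{1-\gamma/2}$. Apply the
proof of Lemma~\ref{LmShave}(b) to each piece, for the flights after the
first. Outside $\cN(\Lambda^4,\rho)$, the rays in question have
$\theta$-measure $\ls\Lambda^4\delta/\rho$ on each fan. Integrating over
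the offset and summing over $j$ gives the bound
$\Lambda^5\delta^2/\rho+\Lambda\rho^{1+\gamma}\ls\delta^{1+\gamma/4}$.
\qed

\section{Proof of Propositions~\ref{PrInv} and~\ref{PrPoin}}

Write $J^+=J_n$ and $B^+=B_0$. Let $J^-$ and $B^-$ be the corresponding
quantities for reversed time. In the coordinates $(r,\varphi)$, stable
and unstable curves have slopes $-(K+cB^+)$ and $K+cB^-$. Put
$S=\kappa_0+B^++B^-$, so that the two slopes differ by $cS$. Let $y$
denote width at collision $0$. The constancy of the Wronskian shows that
\begin{equation}\label{hol}
 |d\theta_n/dy|=S/J^+\quad\text{along unstable curves}.
\end{equation}
Together with the analogous formula for $\theta_{-n}$, this gives,
locally,
\begin{equation}\label{prod}
 d\mu={\rm const}\cdot J^+\,dy\,d\theta_n
 ={\rm const}\cdot\frac{J^+J^-}{S}\,d\theta_n\,d\theta_{-n},
\end{equation}
where in the middle expression $y$ is taken along stable curves.

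We also record a consequence of Lemma~\ref{LmDist}. Let $h$ be constant
on the cells of an $\eta$-partition, and let $T/2\le l\le n$. Then
$h\circ\cF^l$ is constant on $W^s(z)$ for every regular $z$ such that
$z_l$ is not within $O(T^{-0.4})$ of the boundary of a cell. The
excluded points have measure
\begin{equation}\label{bdry}
 \ls\eta^{-4}T^{-0.4}=\eta^4 .
\end{equation}

\medskip\noindent{\em Proof of Proposition~\ref{PrInv}.}
Put $\zeta=\eta^{\gamma/10}$. Call $z$ \emph{good} if it is
$(\eta,\eta^{-1/2})$-regular in both directions of time, $c\ge\zeta$ and
$B^+\ge\zeta$. By Lemma~\ref{LmMeas}(a), the other points have measure
$\ls\eta^b$. For a good $z$, the slopes of $W^s(z)$ and $W^u(z)$ differ
by at least $\zeta^2$. By Lemma~\ref{LmDist}, each slope varies by
$O(\zeta^{10})$ along its curve.

Divide $\cM$ into squares of side about $\eta^2$. Two stable curves
through good points of one square have length $\gs\eta$ and cannot
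cross. So their slopes agree within $O(\zeta^{10})$, and the same holds
for unstable curves. If a square contains a good point, tile it by
rhombi of side $\eta^3$ whose sides have the two slopes found at that
point. The leftover part of the square forms one cell, and so does each
square without good points. This is an $\eta$-partition, and the
leftover parts have total measure $\ls\eta$.

In a rhombus $\Pi$, consider the good points $z$ such that $G$ is
constant on $W^s(z)$, $F$ is constant on $W^u(z)$, and both curves cross
$\Pi$ from side to side. The crossing condition excludes only a fraction
$O(\zeta^8)$ of $\Pi$. Each of the resulting stable curves meets each of
the unstable ones exactly once in $\Pi$. The points of intersection form
a product set $\Pi'$.

On $\Pi'$, up to factors $1+O(\zeta^8)$, the quantity $S$ is constant,
$J^+$ depends only on the stable curve, and $J^-$ depends only on the
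unstable curve. By (\ref{prod}), $\mu|_{\Pi'}$ is a product measure up
to such a factor. Hence the covariance of $F$ and $G$ with respect to
the normalized measure on $\Pi$ is
$\ls\zeta^8+\mu(\Pi\setminus\Pi')/\mu(\Pi)$. Multiply by $\mu(\Pi)$, sum
over $\Pi$, and use (\ref{bdry}). \qed\medskip

We turn to Proposition~\ref{PrPoin}, for which we take $n=2T$. For an
arc $I\subset\pQ$ put $R_I=\{r\in I,\ c\ge1/N\}$. The main step is a
quantitative local ergodic theorem.

\begin{lemma}\label{LmLoc}
Let $I$ be an arc of length $\gs1/N$ on which $K\ge1/N$, and let
$|j|\le2N$. Then there is a number $m(I,j)$ such that
$$
 \int_{R_I}|F\circ\cF^{-j}-m(I,j)|\,d\mu\ls N^{-10}+N^C\|F-G\|_1 .
$$
\end{lemma}

\proof We write $F,G$ for $F\circ\cF^{-j},G\circ\cF^{-j}$; this does not
change $\|F-G\|_1$. Choose successively
$$
 \Lambda_1=N^C,\qquad L=\Lambda_1^2,\qquad\Lambda_2=L^C,\qquad
 \eps_0=\Lambda_2^{-C},
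$$
each exponent being large enough for what follows. The constant $C_*$ is
chosen afterwards, so that $\eta\le\eps_0$. Let
$\eps\in[\eps_0/2,\eps_0]$, let $e$ be a unit coordinate vector, and
consider the pairs $z$, $z'=z+\eps e$ in $R_I$. All the curves below
stay in $U_N$. We call a set \emph{negligible} if its measure is
$\ls N^{-20}\eps$.

Say that a point is \emph{$s$-good} if it is $(2L\eps,L)$-regular and
$G$ is constant on its stable curve. Define \emph{$u$-good} points by
time reversal, with $F$ in place of $G$.

\emph{Step 1. Outside a negligible set of $z$, either both $z$ and $z'$
are $u$-good, or both are $s$-good.} By Lemma~\ref{LmMeas}(b) and
(\ref{bdry}), outside a negligible set, a point that is not $s$-good has
a $(\Lambda_2,2L^2\eps)$-approach in the future. Likewise, a point that
is not $u$-good has one in the past. If the assertion fails, then each
kind of approach occurs for $z$ or for $z'$. By Lemma~\ref{LmShave}(a),
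outside another negligible set, $z$ itself has a
$(2\Lambda_2,\Lambda_2^2\eps)$-approach in both directions. These $z$
are negligible by Lemma~\ref{LmDouble}.

\emph{Step 2. Comparing two unstable curves.} Let $z$ and $z'$ be
$u$-good. Let $W$ and $W'$ be the parts of their unstable curves that
lie over the $r$-intervals of radius $L\eps$ about $z$ and $z'$. The
slope varies by $O(1/L)$ along each of them, and they do not cross.
Hence they stay within $O(\eps)$ of each other over their common range
of $r$. In $U_N$, stable and unstable slopes have opposite signs and
absolute values $\gs1/N$. So the stable curve of any
$(N^2\eps,A_0)$-regular point in the middle half of $W$ crosses $W'$.

Let $D$ consist of the set $\cN(\Lambda_1,N^2L\eps)$ and two kinds of
points of $U_N$:
\begin{itemize}
\item those that are not $(N^2\eps,A_0)$-regular and have no
$(\Lambda_1,A_0N^2\eps)$-approach;
\item the regular ones on whose stable curve $G$ is not constant.
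\end{itemize}
By Lemmas~\ref{LmMeas}(b) and~\ref{LmShave} and by (\ref{bdry}), the set
$D$ is negligible.

Write $\langle\,\cdot\,\rangle_W$ for the average over $W$ with respect
to width. By Lemma~\ref{LmDist} and (\ref{prod}), in reversed time, the
conditional measure of $\mu$ on $W$ is nearly uniform. So Fubini's
theorem gives, for every function $\Phi\ge0$,
\begin{equation}\label{fub}
 \int_{\{z\in R_I\ u\text{-good}\}}\langle\Phi\rangle_W\,d\mu(z)
 \ls\int\Phi\,d\mu .
\end{equation}
In particular, outside a negligible set of $z$, the set $D$ fills at
most one eighth of $W$.

By Lemma~\ref{LmShave}(b), the points of $W\setminus D$ with a
$(\Lambda_1,A_0N^2\eps)$-approach have width $\ls\Lambda_1N^2\eps$. This
is much less than the width of $W$, which is $\gs L\eps/N$. Hence at
least a quarter of $W$ is joined to $W'$ by stable curves on which $G$
is constant.

Along these curves $J^+$ is nearly constant, and $1/N\ls S\ls N$ in
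$U_N$. By (\ref{hol}), the resulting map from $W$ to $W'$ distorts
widths by a factor of at most $N^C$. Since $F$ is constant on $W$ and on
$W'$, averaging over the joining curves gives
$$
 |F(z)-F(z')|\ls N^C\bigl(\langle|F-G|\rangle_W
 +\langle|F-G|\rangle_{W'}\bigr).
$$

\emph{Step 3. Conclusion.} If both points are $s$-good, the same
argument bounds $|G(z)-G(z')|$. We then add $|F-G|(z)+|F-G|(z')$ to
bound $|F(z)-F(z')|$. Integrating with the help of (\ref{fub}), we get
$$
 \int_{\{z,\,z+\eps e\in R_I\}}|F(z+\eps e)-F(z)|\,d\mu
 \ls N^{-20}\eps+N^C\|F-G\|_1 .
$$
On $R_I$ the density of $\mu$ is $\gs1/N$. Any translation of length at
least $\eps_0$ in a coordinate direction is a composition of
$O(1/\eps_0)$ equal steps of the size just considered. Summing over the
steps and averaging over the translations, we obtain
$$
 \iint_{R_I\times R_I}|F(z)-F(\tilde z)|\,d\mu(z)\,d\mu(\tilde z)
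 \ls N^{-18}+N^C\eps_0^{-1}\|F-G\|_1 .
$$
Since $\mu(R_I)\gs1/N$ and $1/\eps_0$ is a fixed power of $N$, the lemma
follows. \qed\medskip

\noindent{\em Proof of Proposition~\ref{PrPoin}.}
Denote the right side of Lemma~\ref{LmLoc} by $\delta$. Cover
$\{K\ge2/N\}$ by $O(N)$ arcs $I$ that have length comparable to $1/N$
and satisfy the assumption of that lemma. By (\ref{trap1}), every $z$
outside a set of measure $\ls N^{-b}$ enters one of the sets $R_I$ at a
time $0\le j\le N$. So it suffices to prove that all the numbers
$m(I,j)$, $0\le j\le N$, agree within $O(N^2\delta)$. To compare them we
use the following consequence of Lemma~\ref{LmLoc}:
\begin{equation}\label{link}
 |m(I,j)-m(I',j+l)|\ls\delta\big/\mu(R_I\cap\cF^{-l}R_{I'}).
\end{equation}

Say that two points of $\pQ$ \emph{see} each other if they are the ends
of a flight with no tangency. Every $x\in\pQ$ sees a point with $K>0$.
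Indeed, some ray from $x$ touches the first scatterer that it meets.
The neighboring rays on one side hit a scatterer at angles that tend to
zero, so the part of it seen from $x$ is not straight.

By compactness, there are finitely many arcs $I_1,\dots,I_q$ with $K>0$,
independent of $N$, with the following property. For each of our small
arcs $I$, there is $\nu$ such that
$\mu(R_I\cap\cF^{-1}R_{I_\nu})\gs1/N$. By (\ref{link}), it remains to
show that
\begin{equation}\label{last}
 |m(I_\nu,j)-m(I_{\nu'},j')|\ls\delta
 \qquad\text{whenever }|j-j'|\le1,\ 0\le j,j'\le N+1 .
\end{equation}
If $\cF$ is mixing, this follows from (\ref{link}), applied with a few
consecutive large values of $l$ that do not depend on $N$.

Suppose now that the scatterers are strictly convex. Consider the graph
whose vertices are the components of $\{K>0\}$, two of them being
adjacent if they contain points that see each other. By (\ref{link})
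with $l=\pm1$, the estimate (\ref{last}) holds if this graph is
connected and contains a closed path of odd length. Only finitely many
fixed arcs and edges are involved.

The set $\{K>0\}$ is dense in $\pQ$. Each point of $\pQ$ has a
neighborhood all of whose points see one and the same component. Hence
any two components on the same scatterer are joined by a path of even
length. Also, two scatterers that see each other carry adjacent
components. Any two scatterers are linked by a chain of scatterers that
see each other: those visible from one point of $Q$ are so linked, and
$Q$ is connected. Finally, take a generic tangent line of a scatterer
$O$, and let $O'$ and $O''$ be the first scatterers it meets in the two
directions. Then $O$, $O'$ and $O''$ all see each other, which gives a
closed path of odd length. This proves (\ref{last}), and with it
Proposition~\ref{PrPoin}. \qed

\end{document}
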